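\documentclass{amsart}
\usepackage{amssymb,mathrsfs,booktabs}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}[section]
\newcommand{\cC}{\mathscr C}
\newcommand{\cD}{\mathscr D}
\newcommand{\cY}{\mathscr Y}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\BEC}{\mathrm{BEC}}
\newcommand{\BSC}{\mathrm{BSC}}
\DeclareMathOperator{\supp}{supp}

\title[Erasures and the Bhattacharyya parameter]{Erasures are the worst noise of a given Bhattacharyya parameter for every binary linear code}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A linear code that corrects random erasures also corrects some amount of noise of any other kind. We determine exactly how much. Previous work shows that binary linear codes of distance $\omega(\log n)$ that are reliable at erasure probability $\lambda$ are reliable on every channel with Bhattacharyya parameter $Z<2^\lambda-1$. We prove that the correct condition is $Z\le\lambda$, with no assumption on the distance.

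This follows from an inequality valid at every block length: on any binary-input memoryless channel, the block error probability of a linear code is at most its block error probability on the erasure channel with the same $Z$. The same holds for the conditional entropy of the codeword. Conversely, we construct codes that achieve the capacity of the erasure channel and fail on every symmetric channel with $Z>\lambda$. In particular, achieving erasure capacity at rate $R$ guarantees decoding on the binary symmetric channel at all crossover probabilities below $\frac12(1-\sqrt{R(2-R)})$, and this value cannot be increased.
\end{abstract}

\maketitle

\section{Introduction}

Decoding a linear code from erasures is a question about the rank of a random submatrix. For this reason, code families are often understood on the binary erasure channel (BEC) well before they are understood elsewhere. Reed--Muller codes are one example \cite{KKMPSU,RP,AS}, and tensor codes are a recent addition to the families that achieve erasure capacity \cite{PSZ}. It is therefore useful to know what erasure performance alone implies. We consider the following problem: \emph{on which channels is every sequence of linear codes reliable, provided that it is reliable on the $\BEC(\lambda)$?}

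The answer involves the Bhattacharyya parameter of a channel $W:\{0,1\}\to\cY$,
$$
Z(W)=\sum_{y\in\cY}\sqrt{W(y|0)W(y|1)} .
$$
It equals $\lambda$ for the $\BEC(\lambda)$ and $2\sqrt{\delta(1-\delta)}$ for the binary symmetric channel $\BSC(\delta)$. Write $P_B$ for the error probability of optimal block decoding. Our main result is that
\begin{equation}\label{eq:main}
P_B(W,\cC)\le P_B\big(\BEC(Z(W)),\cC\big)
\end{equation}
for every binary linear code $\cC$ and every channel $W$, symmetric or not.

\smallskip
\emph{Noise and erasures.}
Our starting point is the approach of Pathegama and Barg \cite{PB} to smoothing. Using Samorodnitsky's inequalities \cite{S16,S20}, they bound the divergence between a noisy linear code and the uniform distribution by the erasure entropy of the dual code. Their bound holds code by code, so any result on erasures becomes a result on smoothing. We seek a bound of this kind for the decoding problem, with the best possible erasure probability.

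\smallskip
\emph{From erasures to errors.}
H{\k a}z{\l}a, Samorodnitsky, and Sberlo \cite{HSS} proved that the condition $Z(W)<2^\lambda-1$ suffices for codes of distance $\omega(\log n)$. Abawonse, H{\k a}z{\l}a, and O'Donnell \cite{AHO} extended this to all finite fields. Kougang-Yombi and H{\k a}z{\l}a \cite{KH} improved it for codes of linear distance, by an amount that vanishes with the relative distance. To our knowledge, $2^\lambda-1$ has remained the best general bound.

These proofs all pass through the weight distribution. For codes of rate $R$ that achieve BEC capacity, the general bound reads $R<1-\log(1+Z)$. This is the cutoff rate, above which the union--Bhattacharyya bound gives nothing. Inequality \eqref{eq:main} yields the larger range $R<1-Z$, which we show to be optimal.

\smallskip
\emph{Extremal channels.}
The BEC is known to be the worst channel of a given $Z$ in several settings that reduce to single-letter calculations. They include belief propagation on trees \cite{Kh}, the Bhattacharyya recursion of polar codes \cite{Ar,HKU}, and the random coding exponent \cite{Al}. These results suggest the form of \eqref{eq:main}, but their proofs do not apply to optimal decoding of an arbitrary code.

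Our proof joins $W$ to the BEC by a path of channels with constant $Z$ and differentiates along it. Differentiating in the channel parameter is a standard device in the study of sharp thresholds \cite{TZ} and area theorems \cite{MMRU}, where degradation determines the sign of the derivative. Our path is not ordered by degradation, and the sign comes from linearity, through an averaging argument like the one in Plotkin's bound.

\smallskip
Our contributions are as follows:
\begin{enumerate}
\item inequality \eqref{eq:main} and its counterpart for conditional entropy (Theorems \ref{thm:block} and \ref{thm:entropy});
\item a matching converse, which solves the problem above for all symmetric channels (Corollary~\ref{cor:exact});
\item two further results for codes of linear distance: an extension of the BSC bound of \cite{KH}, and a proof that binary linear codes correct random errors beyond the Johnson radius.
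\end{enumerate}

Section \ref{sec:prelim} contains notation and earlier results. Sections \ref{sec:block} and \ref{sec:entropy} prove the two inequalities. Section \ref{sec:threshold} identifies the threshold, and Section \ref{sec:distance} treats codes of linear distance. Two proofs are deferred to the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\log$ for the binary logarithm and $h$ for the binary entropy function.

\emph{Codes.} A linear code $\cC\subset\F_2^n$ has rate $R(\cC)$ and distance $d(\cC)$. The support of a subspace is the union of the supports of its vectors. For $S\subset[n]$, let $\cC_S=\{c\in\cC:\supp c\subset S\}$ and $k(S)=\dim\cC_S$. We write $S\sim\lambda$ if $S$ contains each coordinate independently with probability $\lambda$.

\emph{Channels.} Channels are memoryless, with binary input and finite output alphabet. A channel is \emph{symmetric} if $W(y|1)=W(\pi(y)|0)$ for an involution $\pi$ of $\cY$. Let $X$ be uniform on $\cC$ and let $Y$ be the output of $n$ uses of $W$. We denote by $P_B(W,\cC)$ the error probability of the maximum a posteriori (MAP) estimate of $X$. Similarly, $P_b(W,\cC)$ is the error probability of the MAP estimate of $X_i$, averaged over $i$, and $H(W,\cC)=H(X|Y)$. In particular,
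\begin{equation}\label{eq:bec}
P_B(\BEC(\lambda),\cC)=\E_{S\sim\lambda}\big(1-2^{-k(S)}\big),\qquad
H(\BEC(\lambda),\cC)=\E_{S\sim\lambda}\,k(S).
\end{equation}
Both quantities are nondecreasing in $\lambda$. Subadditivity of entropy gives
\begin{equation}\label{eq:bitbec}
H(\BEC(\lambda),\cC)\le 2nP_b(\BEC(\lambda),\cC).
\end{equation}

A sequence $(\cC_n)_n$ is \emph{reliable} on $W$ if $P_B(W,\cC_n)\to0$. It \emph{achieves BEC capacity at rate $R$} if $R(\cC_n)\to R$ and it is reliable on the $\BEC(\lambda)$ for all $\lambda<1-R$.

\subsection{Known comparisons}
For the $\BSC(\delta)$, the law of $Y$ is the noisy code distribution, denoted by $T_\delta f_\cC$ in \cite{PB}. Let $U_n$ be the uniform distribution on $\F_2^n$. It is shown in \cite{PB} that
\begin{equation}\label{eq:PB}
n\big(1-R(\cC)-h(\delta)\big)\le D(T_\delta f_\cC\|U_n)\le H\big(\BEC((1-2\delta)^2),\cC^\bot\big).
\end{equation}
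We quote the binary cases of the next two results for comparison only.

\begin{theorem}[\cite{HSS,AHO}]\label{thm:HSS}
Let $(\cC_n)_n$ be linear codes with $d(\cC_n)=\omega(\log n)$ that are reliable on the $\BEC(\lambda)$. Then they are reliable on every $W$ with $Z(W)<2^\lambda-1$.
\end{theorem}

For $0<\gamma<2\delta<1$, put
$$
\Phi(\gamma,\delta)=h(\delta)-\gamma-(1-\gamma)\,h\Big(\frac{\delta-\gamma/2}{1-\gamma}\Big).
$$

\begin{theorem}[\cite{KH}]\label{thm:KH}
Let $(\cC_n)_n$ be linear codes with $d(\cC_n)\ge\partial n$ and $P_b(\BEC(\lambda),\cC_n)\to0$. If $0<\partial<2\delta<1$ and $\Phi(\partial,\delta)>-\partial\log(2^\lambda-1)$, then they are reliable on the $\BSC(\delta)$.
\end{theorem}

\section{Block error probability}\label{sec:block}

In this section we define the path of channels and use it to prove \eqref{eq:main}.

\subsection{A path of constant Bhattacharyya parameter}
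Let $\cY^\circ$ be the set of outputs with $W(y|0)W(y|1)>0$. For $y\in\cY^\circ$, put
$$
g(y)=\sqrt{W(y|0)W(y|1)},\qquad \ell(y)=\frac12\ln\frac{W(y|0)}{W(y|1)}.
$$
We introduce two new symbols $\underline0$ and $\underline1$, which reveal the input, and set $\ell(\underline0)=\ell(\underline1)=0$.

\begin{definition}
For $t\in[0,1]$, the channel $W_t:\{0,1\}\to\cY^\circ\cup\{\underline0,\underline1\}$ is given by
$$
W_t(y|b)=g(y)e^{t(-1)^b\ell(y)}\quad(y\in\cY^\circ),\qquad
W_t(\underline b|b)=1-\sum_{y\in\cY^\circ}W_t(y|b).
$$
\end{definition}

On $\cY^\circ$ we have $W_t(y|b)=W(y|b)^{(1+t)/2}W(y|1-b)^{(1-t)/2}$. Hence $W_t(\underline b|b)\ge0$ by H\"older's inequality. The channel $W_1$ is obtained from $W$ by merging, for each $b$, the outputs that can arise only from $b$. For $W_0$, the outputs in $\cY^\circ$ carry no information and have total probability $Z(W)$. Thus $W_1$ is equivalent to $W$, and $W_0$ is equivalent to the $\BEC(Z(W))$.

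Given a word $y$ of $n$ outputs of $W_t$, let $\cC(y)$ be the set of codewords that agree with all its revealed symbols. Since $\cC$ is linear, $\cC(y)$ is either empty or an affine subspace. Define the \emph{score}
$$
\Lambda_y(x)=\sum_{i=1}^n(-1)^{x_i}\ell(y_i).
$$
The joint law of $X$ and $Y$ under $W_t$ is supported on the pairs with $x\in\cC(y)$, where it has the form
\begin{equation}\label{eq:joint}
P_t(x,y)=a_t(y)\,e^{t\Lambda_y(x)},\qquad a_t(y)\ge0 .
\end{equation}
We write $\E_t$ for the expectation under $P_t$. Let $Y^{(i)}$ be the word $Y$ with its $i$th symbol replaced by $\underline{X_i}$.

\begin{lemma}\label{lem:derivative}
Let $F_t(x,y)$ be defined for all pairs with $x\in\cC(y)$ and differentiable in $t$. Then
\begin{equation}\label{eq:derivative}
\frac{d}{dt}\E_tF_t(X,Y)=\E_t\frac{\partial F_t}{\partial t}(X,Y)+
\E_t\sum_{i=1}^n(-1)^{X_i}\ell(Y_i)\big[F_t(X,Y)-F_t(X,Y^{(i)})\big].
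\end{equation}
\end{lemma}

\begin{proof}
For a fixed function $f$ of one output symbol, the definition of $W_t$ gives
$$
\frac{d}{dt}\sum_yW_t(y|b)f(y)=\sum_yW_t(y|b)\,(-1)^b\ell(y)\,[f(y)-f(\underline b)].
$$
Apply the product rule to $|\cC|^{-1}\sum_{x,y}F_t(x,y)\prod_iW_t(y_i|x_i)$, and use this identity for each factor $W_t(y_i|x_i)$.
\end{proof}

\subsection{The main inequality}

\begin{theorem}\label{thm:block}
For every binary linear code $\cC$ and every channel $W$, the function $t\mapsto P_B(W_t,\cC)$ is nonincreasing on $[0,1]$. Consequently,
$$
P_B(W,\cC)\le P_B\big(\BEC(Z(W)),\cC\big).
$$
\end{theorem}

\begin{proof}
Fix a total order on $\cC$. Given $y$ with $\cC(y)\neq\emptyset$, list $\cC(y)$ as $x^1,\dots,x^M$ by decreasing score, using the fixed order to break ties. By \eqref{eq:joint}, the word $x^1$ is a MAP estimate for every $t\in[0,1]$. Let $F(x,y)$ be the indicator of $x\ne x^1$. Then $F$ does not depend on $t$, and $P_B(W_t,\cC)=\E_tF(X,Y)$. We show that each $y$ makes a nonpositive contribution to the right-hand side of \eqref{eq:derivative}.

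Fix $y$ and $t$. Put $p_j=P_t(x^j,y)$ and $p_{M+1}=0$, so that $p_1\ge\dots\ge p_{M+1}$. Define
$$
A_j=\bigcup_{l\le j}\supp(x^l+x^1),\qquad w(A)=\sum_{i\in A}(-1)^{x^1_i}\ell(y_i).
$$
Thus $A_j$ is the set of coordinates on which $x^1,\dots,x^j$ do not all agree, and $A_1=\emptyset$.

Suppose that $X=x^j$. Revealing coordinate $i$ deletes from the list the words that differ from $x^j$ there. It shifts all remaining scores by the same amount, so their order is unchanged. Hence $F(X,Y)-F(X,Y^{(i)})$ equals $1$ if $j\ge2$ and each of $x^1,\dots,x^{j-1}$ differs from $x^j$ at $i$, and it equals $0$ otherwise. Since the alphabet is binary, the first case occurs exactly when $j\ge2$ and $i\in A_j\setminus A_{j-1}$. In that case $(-1)^{x^j_i}=-(-1)^{x^1_i}$. Summing by parts, we find that the contribution of $y$ is
\begin{equation}\label{eq:abel}
-\sum_{j=2}^Mp_j\big(w(A_j)-w(A_{j-1})\big)=-\sum_{j=2}^M(p_j-p_{j+1})\,w(A_j).
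\end{equation}

It remains to prove that $w(A_j)\ge0$. Let $V$ be the span of $x^2+x^1,\dots,x^j+x^1$. Its support is $A_j$, and each coordinate in $A_j$ equals $1$ on exactly half of $V$. Therefore,
$$
w(A_j)=\frac1{|V|}\sum_{v\in V}2w(\supp v)=\frac1{|V|}\sum_{v\in V}\big(\Lambda_y(x^1)-\Lambda_y(x^1+v)\big).
$$
Since $\cC(y)$ is affine, it contains $x^1+V$. The word $x^1$ has the largest score in $\cC(y)$, so every term on the right is nonnegative. Hence \eqref{eq:abel} is nonpositive.
\end{proof}

\begin{remark}\label{rem:general}
The proof applies without change to cosets of linear codes, and to a different channel in each coordinate. The inequality also holds for continuous outputs, such as those of the Gaussian channel. Indeed, quantizing the output cannot decrease $P_B$, finite quantizations approximate $Z(W)$ arbitrarily well, and \eqref{eq:bec} is continuous in $\lambda$.
\end{remark}

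\begin{remark}
Linearity cannot be dropped. Consider the code formed by the $n$ vectors of weight one, and let $0<\delta<1/2$. On the $\BEC(\lambda)$ it is decoded correctly with probability at least $1-\lambda$. On the $\BSC(\delta)$, the likelihood of any codeword is at most $(1-\delta)/\delta$ times that of the zero vector. The probability of correct decoding is therefore at most $(1-\delta)/(\delta n)$.
\end{remark}

\section{Conditional entropy and smoothing}\label{sec:entropy}

Some families are known to correct erasures only under bit decoding. To cover them, we prove the corresponding inequality for entropy.

\begin{theorem}\label{thm:entropy}
For every binary linear code $\cC$ and every channel $W$,
$$
H(W,\cC)\le H\big(\BEC(Z(W)),\cC\big).
$$
\end{theorem}

\begin{proof}
In this proof entropy is measured in nats. Let $\mu_{t,y}$ be the distribution on $\cC(y)$ proportional to $e^{t\Lambda_y}$. By \eqref{eq:joint}, it is the posterior law of $X$. Apply Lemma \ref{lem:derivative} to $F_t(x,y)=-\ln\mu_{t,y}(x)$. The first term in \eqref{eq:derivative} vanishes because $\sum_x\mu_{t,y}(x)=1$ for all $t$.

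Revealing a coordinate conditions the posterior on its value. Hence the bracket in \eqref{eq:derivative} equals $-\ln\mu_{t,Y}\{x:x_i=X_i\}$. With $m_i=\E_t[(-1)^{X_i}|Y]$, we obtain
$$
\frac{d}{dt}H(W_t,\cC)=\E_t\sum_i\ell(Y_i)\,\psi(m_i),\qquad
\psi(m)=-\frac{1+m}2\ln\frac{1+m}2+\frac{1-m}2\ln\frac{1-m}2 .
$$
Since $\psi''(m)=m/(1-m^2)$ and $\psi(\pm1)=0$, on $[-1,1]$ we have
$$
\psi(m)=\sum_{r=3,5,7,\dots}\frac{m^r-m}{r(r-1)} .
$$
It therefore suffices to prove, for each $y$ of positive probability, each $t>0$, and each odd $r$, that
\begin{equation}\label{eq:odd}
\sum_i\ell(y_i)m_i^r\le\sum_i\ell(y_i)m_i .
\end{equation}

Write $\mu=\mu_{t,y}$, and let $\nu$ be the law of the sum of $r$ independent samples from $\mu$. Since $r$ is odd, $\nu$ is supported on the affine space $\cC(y)$. The two sides of \eqref{eq:odd} are $\E_\nu\Lambda_y$ and $\E_\mu\Lambda_y$. Adding an independent vector does not decrease entropy, so
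$$
t\big(\E_\mu\Lambda_y-\E_\nu\Lambda_y\big)=D(\nu\|\mu)+H(\nu)-H(\mu)\ge0 .
$$
This proves \eqref{eq:odd}, and thus $H(W_1,\cC)\le H(W_0,\cC)$.
\end{proof}

On the BSC we have $D(T_\delta f_\cC\|U_n)=n-H(Y)=n(1-R(\cC)-h(\delta))+H(X|Y)$. We obtain a companion to \eqref{eq:PB}, in which the code itself takes the place of its dual.

\begin{corollary}
For every binary linear code $\cC$,
$$
0\le D(T_\delta f_\cC\|U_n)-n\big(1-R(\cC)-h(\delta)\big)\le H\big(\BEC(2\sqrt{\delta(1-\delta)}),\cC\big).
$$
\end{corollary}

The passage from entropy to bit errors is standard; see, for instance, \cite[Lemma~7]{Ka}. Let $I(W)$ be the mutual information of $W$ under the uniform input.

\begin{corollary}\label{cor:bit}
If $Z=Z(W)<\lambda\le1$, then for every binary linear code $\cC$,
$$
P_b(W,\cC)\le\frac{1-Z}{(\lambda-Z)\,I(W)}\;P_b(\BEC(\lambda),\cC).
$$
\end{corollary}

\begin{proof}
Let $W'$ be obtained by erasing the output of $W$ with probability $\eta=(\lambda-Z)/(1-Z)$. Then $Z(W')=\lambda$. Let $Y$ be the output of $W$, and write $Y_{\sim i}$ for $Y$ without its $i$th symbol. For every set $S$,
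$$
H(X|Y_{S^c})\ge I(X;Y_S|Y_{S^c})=H(Y_S|Y_{S^c})-\sum_{i\in S}H(Y_i|X_i)\ge\sum_{i\in S}I(X_i;Y_i|Y_{\sim i}).
$$
By concavity, the mutual information of $W$ under the input law $(u,1-u)$ is at least $2I(W)\min(u,1-u)$. So the $i$th summand is at least $2I(W)$ times the MAP error probability of $X_i$ given $Y_{\sim i}$, which is no smaller than that given $Y$. Averaging over $S\sim\eta$ yields $H(W',\cC)\ge2\eta I(W)nP_b(W,\cC)$. Now apply Theorem \ref{thm:entropy} to $W'$ and use \eqref{eq:bitbec}.
\end{proof}

\section{The exact threshold}\label{sec:threshold}

We next show that the erasure probability $Z(W)$ in Theorem \ref{thm:block} cannot be lowered. This remains true for capacity-achieving codes that meet the distance requirement of Theorem \ref{thm:HSS}.

\begin{theorem}\label{thm:converse}
For every $\lambda\in(0,1)$ there is a sequence of linear codes $\cC_n$ of growing length $n$, with $R(\cC_n)\to1-\lambda$ and $d(\cC_n)>\sqrt n$, such that
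\begin{enumerate}
\item $P_B(\BEC(\lambda),\cC_n)\to0$;
\item $P_B(W,\cC_n)\to1$ for every symmetric channel $W$ with $Z(W)>\lambda$.
\end{enumerate}
\end{theorem}

The codes are constructed in Appendix \ref{app:converse}. Theorems \ref{thm:block} and \ref{thm:converse} together solve the problem stated in the introduction.

\begin{corollary}\label{cor:exact}
Let $W$ be a symmetric channel and let $\lambda\in(0,1)$. The following are equivalent:
\begin{enumerate}
\item $Z(W)\le\lambda$;
\item $P_B(W,\cC)\le P_B(\BEC(\lambda),\cC)$ for every binary linear code $\cC$;
\item every sequence of binary linear codes that is reliable on the $\BEC(\lambda)$ is reliable on $W$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:capacity}
Linear codes that achieve BEC capacity at rate $R\in(0,1)$ are reliable on every channel with $Z(W)<1-R$. In particular, they are reliable on the $\BSC(\delta)$ for
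$$
\delta<\tfrac12\big(1-\sqrt{R(2-R)}\big).
$$
Neither bound can be increased, for any $R$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:block}, and then Theorem \ref{thm:converse} with $\lambda=1-R$. The bound on $\delta$ is the solution of $2\sqrt{\delta(1-\delta)}=1-R$ in $(0,1/2)$.
\end{proof}

Table \ref{tab} gives numerical values. The remaining gap to the Shannon limit is unavoidable: closing it for a particular family requires information beyond the fact that the family achieves BEC capacity.

\begin{table}[ht]
\begin{tabular}{lcccc}
\toprule
Rate $R$ & $0.1$ & $0.25$ & $0.5$ & $0.75$\\
\midrule
Earlier guarantee (Theorem \ref{thm:HSS}) & $0.2500$ & $0.1342$ & $0.0449$ & $0.0090$\\
Optimal guarantee (Corollary \ref{cor:capacity}) & $0.2821$ & $0.1693$ & $0.0670$ & $0.0159$\\
Shannon limit & $0.3160$ & $0.2145$ & $0.1100$ & $0.0417$\\
\bottomrule
\end{tabular}
\medskip
\caption{Crossover probabilities for codes that achieve BEC capacity.}\label{tab}
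\end{table}

\begin{remark}
Our inequalities concern recovery of the whole codeword of a binary code. We do not prove a version for larger alphabets, or for recovery of a coset in a pair of nested codes.
\end{remark}

\section{Codes of linear distance}\label{sec:distance}

\subsection{Distance and erasures}
Theorem \ref{thm:block} has no error term, so it also transfers exponentially small error probabilities. This gives a family of bounds that contains Theorem \ref{thm:KH}.

\begin{theorem}\label{thm:distance}
Let $\lambda,\partial\in(0,1)$, and let $(\cC_n)_n$ be linear codes with $d(\cC_n)\ge\partial n$ and $P_b(\BEC(\lambda),\cC_n)\to0$. For $\rho\in(0,1]$, put
$$
z_\rho=\frac{2^{\rho\lambda}-1}{2^\rho-1},\qquad\gamma_\rho=2\partial(1-2^{-\rho}).
$$
If $\gamma_\rho<2\delta<1$ and $\Phi(\gamma_\rho,\delta)>-\gamma_\rho\log z_\rho$ for some $\rho$, then $(\cC_n)_n$ is reliable on the $\BSC(\delta)$.
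\end{theorem}

The proof is in Appendix \ref{app:distance}. The choice $\rho=1$ is Theorem \ref{thm:KH}, while for $\rho\to0$ the condition becomes $2\sqrt{\delta(1-\delta)}<\lambda$. For example, when $\lambda=1/2$ and $\partial=0.02$, Theorem \ref{thm:KH} stops below $\delta=0.05$, whereas small $\rho$ covers $\delta=0.0669$.

\subsection{Distance alone}
Linear codes of relative distance $\partial$ are reliable on the BSC below the Johnson radius $J(\partial)=\frac12(1-\sqrt{1-2\partial})$; see \cite{KH}. That paper asks whether the Johnson radius can be exceeded over small alphabets, and proves that it can for alphabets of size at least $4$ in a range of distances. We close with the binary case. It is independent of Theorem \ref{thm:block} and follows from the lower bound on smoothing in \eqref{eq:PB}.

We need two classical facts. First, the Elias bound is not tight \cite{MRRW}: for $0<\partial<1/2$ there is an $R^*<1-h(J(\partial))$ such that $d(\cC_n)\ge\partial n$ implies $\limsup R(\cC_n)\le R^*$. Second, linear codes with $d(\cC_n)\to\infty$ have a sharp threshold \cite{TZ}: if $\limsup P_B(\BSC(\delta),\cC_n)<1$ for some $\delta<1/2$, then they are reliable on the $\BSC(\delta')$ for every $\delta'<\delta$.

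\begin{proposition}
For every $\partial\in(0,1/2)$ there is a $\delta\in(J(\partial),1/2)$ such that all sequences of binary linear codes with $d(\cC_n)\ge\partial n$ are reliable on the $\BSC(\delta)$.
\end{proposition}

\begin{proof}
Use a code $\cC$ of rate $R$ and distance at least $\partial n$ on the $\BSC(\delta)$, where $0<\delta<1/2$. Put $\theta=1-2\delta$ and $s=1-\theta^2$. Let $e_i$ and $m_i$ be the conditional means of $(-1)^{X_i}$ given $Y_{\sim i}$ and given $Y$, respectively. By \eqref{eq:PB}, the chain rule, and the inequality $1-h(\frac{1-u}2)\le u^2$,
$$
n(1-R-h(\delta))\le n-H(Y)\le\sum_i\big(1-H(Y_i|Y_{\sim i})\big)\le\sum_i\E(\theta e_i)^2\le\sum_i\E e_i^2 .
$$
Bayes' rule gives
$$
\E[1-m_i^2\,|\,Y_{\sim i}]=\frac{s(1-e_i^2)}{1-\theta^2e_i^2}\le s(1-se_i^2).
$$
Now let the decoder output a sample $X'$ from the posterior; compare \cite{AG} for a related link between distance and decoding. The expected distance between $X$ and $X'$ is $\frac12\sum_i\E(1-m_i^2)$. It is also at least $\partial n\Pr(X'\ne X)\ge\partial nP_B$. Therefore,
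$$
\partial\,P_B(\BSC(\delta),\cC)\le\frac s2\Big(1-s\big(1-R-h(\delta)\big)\Big).
$$
The right-hand side increases with $R$. At $\delta=J(\partial)$ we have $s/2=\partial$, so with $R=R^*$ it is strictly less than $\partial$. By continuity, the same is true at some $\delta_1\in(J(\partial),1/2)$ depending only on $\partial$. The sharp threshold then gives reliability for all $\delta<\delta_1$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:converse}}\label{app:converse}

We place repetition codes of every order inside a capacity-achieving code. The construction is an instance of multilevel coding, and it imitates the repetition subcodes of a polar code \cite{Ar}.

Let $m\to\infty$ and $N=m^{10}$. Divide the coordinates into $m$ parts, where part $r$ consists of $N$ blocks of size $r$. The length $n=Nm(m+1)/2$ lies between $m^{12}/2$ and $m^{12}$. For $x\in\F_2^n$, let $\tau_r(x)\in\F_2^N$ list the first bits of the blocks in part $r$. Let $\sigma_r(x)\in\F_2^{(r-1)N}$ list the sums of each of these bits with the other bits of its block. Define
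$$
\cC=\{x:\ G_r\sigma_r(x)=0\text{ and }K_r\tau_r(x)=0\text{ for all }r\le m,\ \ Lx=0\}.
$$
Here $G_r$, $K_r$, and $L$ are independent uniformly random binary matrices with
$$
\lceil N(r\lambda-\lambda^r)\rceil+2m^8,\qquad\lceil N\lambda^r\rceil+2m^8,\qquad m^8
$$
rows, respectively. There are $\lambda n+O(m^9)$ checks in total, so $R(\cC)\ge1-\lambda-o(1)$.

\emph{Erasures and distance.}
Let $S\sim\lambda$. Let $v_r$ be the number of completely erased blocks in part $r$, and let $u_r$ be the number of erasures in that part minus $v_r$. Their means are $N\lambda^r$ and $N(r\lambda-\lambda^r)$, and their variances are at most $Nm^2=m^{12}$. By Chebyshev's inequality, with probability at least $1-2m^{-3}$, none of these $2m$ variables exceeds its mean by more than $m^8$. Fix such an $S$.

The image under $\sigma_r$ of the vectors supported on $S$ has dimension $u_r$. The image under $\tau_r$ of those among them with $\sigma_r(x)=0$ has dimension $v_r$. A random matrix with $a$ rows fails to be injective on a fixed subspace of dimension $u$ with probability at most $2^{u-a}$. So, with probability at least $1-2m2^{-m^8}$, all the $G_r$ and $K_r$ are injective on the respective images. In that case any $x\in\cC_S$ has $\sigma_r(x)=0$ and then $\tau_r(x)=0$ for all $r$, and hence $x=0$. It follows that the ensemble average of $P_B(\BEC(\lambda),\cC)$ tends to zero.

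The expected number of nonzero vectors of weight at most $\sqrt n$ in the kernel of $L$ is at most $(n+1)^{\sqrt n}2^{-m^8}\to0$. By Markov's inequality, we can therefore fix the matrices so that claim (1) holds and $d(\cC)>\sqrt n$ for large $m$. The converse to the coding theorem for the BEC now shows that $R(\cC)\to1-\lambda$.

\emph{Other channels.}
Let $W$ be symmetric with $Z(W)>\lambda$. Denote by $W^{[r]}$ the channel that sends one bit $r$ times through $W$, and by $\epsilon_r$ its MAP error probability for a uniform bit. Chernoff's theorem \cite[Sec.~11.9]{CT} gives
$$
\lim_{r\to\infty}\epsilon_r^{1/r}=\inf_{0<\alpha<1}\sum_yW(y|0)^\alpha W(y|1)^{1-\alpha}=Z(W).
$$
The last equality holds because the sum is convex in $\alpha$ and invariant under $\alpha\mapsto1-\alpha$. Fix $r$ with $2\epsilon_r>\lambda^r$. The channel $W^{[r]}$ is symmetric, and $h(u)\ge2u$ on $[0,1/2]$. Hence its capacity is at most $1-2\epsilon_r<1-\lambda^r$.

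For $m\ge r$, let $\cD\subset\cC$ consist of the codewords that vanish outside part $r$ and are constant on each of its blocks. Only $K_r$ and $L$ constrain such vectors, so
$$
\dim\cD\ge N(1-\lambda^r)-3m^8-1=N\big(1-\lambda^r-o(1)\big).
$$
Telling the decoder the coset $X+\cD$ cannot increase its error probability. By symmetry of $W$, the remaining task is to decode $\cD$, viewed as a code of length $N$ on the fixed channel $W^{[r]}$. The rate of this code exceeds the capacity by a positive constant for large $m$. By the strong converse \cite{Wo}, its error probability tends to one. This proves claim (2).\qed

\section{Proof of Theorem \ref{thm:distance}}\label{app:distance}

Fix $\rho$ and write $\gamma=\gamma_\rho$. For a linear code $\cC$, let $\phi(z)=\E_{S\sim z}2^{\rho k(S)}$. The case $\rho=1$ of the next lemma is the weight enumerator bound of \cite{S20,HSS}.

\begin{lemma}\label{lem:moment}
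We have $\log\phi(z_\rho)\le\rho\,\E_{S\sim\lambda}k(S)$.
\end{lemma}

\begin{proof}
We prove this by induction on $n$ for every set function $k$ whose increments $k(S\cup\{i\})-k(S)$ lie in $[0,1]$. The case $n=0$ is trivial. Let $z=z_\rho$. Define $a_0$ and $a_1$ so that $2^{\rho a_0}$ and $2^{\rho a_1}$ are the conditional means of $2^{\rho k(S)}$ given $n\notin S$ and given $n\in S$. Then $u=a_1-a_0\in[0,1]$. The function $u\mapsto\log(1-z+z2^{\rho u})$ is convex, and it takes the values $0$ and $\rho\lambda$ at $u=0$ and $u=1$. Hence
$$
\log\phi(z)=\rho a_0+\log(1-z+z2^{\rho u})\le\rho\big((1-\lambda)a_0+\lambda a_1\big).
$$
It remains to apply the induction hypothesis to $a_0$ and $a_1$.
\end{proof}

\begin{lemma}\label{lem:decay}
If $d(\cC)\ge\partial n$, then $z^{-\gamma n}(\phi(z)-1)$ is nondecreasing on $(0,1)$.
\end{lemma}

\begin{proof}
Removing $i$ from $S$ lowers $k(S)$ by one if $i\in\supp\cC_S$, and leaves it unchanged otherwise. By Plotkin's argument,
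$$
|\supp\cC_S|\ge2\partial n(1-2^{-k(S)})\ge2\partial n(1-2^{-\rho k(S)}).
$$
Therefore,
\begin{align*}
z\phi'(z)&=\E_{S\sim z}\sum_{i\in S}\big(2^{\rho k(S)}-2^{\rho k(S\setminus\{i\})}\big)\\
&=(1-2^{-\rho})\,\E_{S\sim z}\big[2^{\rho k(S)}|\supp\cC_S|\big]\ge\gamma n(\phi(z)-1).\qedhere
\end{align*}
\end{proof}

By \eqref{eq:bitbec} and Lemma \ref{lem:moment}, the codes $\cC_n$ satisfy $\phi(z_\rho)\le2^{o(n)}$. Lemma \ref{lem:decay} then gives, for $0<z\le z_\rho$,
\begin{equation}\label{eq:exponent}
P_B(\BEC(z),\cC_n)\le\frac{\phi(z)-1}{2^\rho-1}\le2^{o(n)}(z/z_\rho)^{\gamma n}.
\end{equation}
Take $q=(\delta-\gamma/2)/(1-\gamma)\in(0,\delta)$ and $z=2\sqrt{q(1-q)}$. Expanding the binary divergence, we find that $D(\delta\|q)+\gamma\log z=-\Phi(\gamma,\delta)$. The hypothesis of the theorem thus reads
\begin{equation}\label{eq:hyp}
D(\delta\|q)+\gamma\log(z/z_\rho)<0 .
\end{equation}
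In particular, $z<z_\rho$.

Decoding by coset leaders is optimal on both the $\BSC(\delta)$ and the $\BSC(q)$, and it fails on the same set of error vectors. On the $\BSC(\delta)$, the error has weight within $n^{2/3}$ of $\delta n$ with probability $1-o(1)$. Each such vector is $2^{nD(\delta\|q)+o(n)}$ times as likely on the first channel as on the second. Hence, by Theorem \ref{thm:block},
$$
P_B(\BSC(\delta),\cC_n)\le o(1)+2^{nD(\delta\|q)+o(n)}P_B(\BEC(z),\cC_n).
$$
The right-hand side tends to zero by \eqref{eq:exponent} and \eqref{eq:hyp}.\qed

\end{document}
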